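\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Maximum of the scale-inhomogeneous Gaussian free field]{Convergence in law of the maximum of the two-dimensional Gaussian free field with scale-dependent variance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G70, 60G60, 60J80}
\keywords{extreme value theory, Gaussian free field, branching Brownian motion, multiplicative chaos}

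\begin{abstract}
We study the scale-inhomogeneous Gaussian free field of Arguin and Ouimet. For every variance profile that has bounded variation and is bounded away from zero, we show that the maximum converges in law after a deterministic centering. The limit is a Gumbel variable shifted by the logarithm of the mass of a Gaussian multiplicative chaos. For every profile with finitely many values, we prove convergence with an explicit centering. For smooth strictly decreasing profiles, we obtain the correction of order $(\log N)^{1/3}$. For inhomogeneous profiles, convergence was previously known only in the regime of weak correlations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

For a rectangle $R\subset\Z^2$, let $\partial R$ be the set of its points that have a neighbor outside $R$, and let $R^o=R\setminus\partial R$. The Gaussian free field (GFF) $\phi^R$ is the centered Gaussian field whose covariance $G_R$ is $\pi/2$ times the Green function of simple random walk killed on $\partial R$. If $R\subset R'$, we always couple the two fields by the Markov property: $\phi^{R'}-\phi^R$ is harmonic in $R^o$ and independent of $\phi^R$.

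Fix a real number $N\ge2$, put $n=\log N$, and let $\|\cdot\|$ be the sup norm. For $\lambda\in(0,1]$, set
\[
[v]_\lambda=\{w:\|w-v\|\le\tfrac12N^{1-\lambda}\},\qquad
\phi^R_v(\lambda)=\E\big[\phi^R_v\,\big|\,\phi^R_w,\ w\notin(R\cap[v]_\lambda)^o\big].
\]
A \emph{profile} is a left-continuous function $\sigma:[0,1]\to(0,\infty)$ of bounded variation, continuous at $0$, with $\inf\sigma>0$.

\begin{definition}
The scale-inhomogeneous GFF on $R$ with profile $\sigma$ is
\[
\psi^R_v=\sigma(1)\phi^R_v-\int_{(0,1)}\phi^R_v(\lambda)\,d\sigma(\lambda).
\]
We write $\psi=\psi^{V_N}$ and $\phi=\phi^{V_N}$, where $V_N=[0,N]^2\cap\Z^2$.
\end{definition}

If $\sigma=\sigma_i$ on $(\lambda_{i-1},\lambda_i]$, with $0=\lambda_0<\dots<\lambda_M=1$, we speak of a \emph{step profile}. Summation by parts then gives $\psi_v=\sum_i\sigma_i(\phi_v(\lambda_i)-\phi_v(\lambda_{i-1}))$ with $\phi_v(0)=0$, which is the field of \cite{AO}.

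\subsection{Main results}

The limit law depends on the profile through two numbers only. Put $\sigma_0=\sigma(0)$ and
\[
\theta=2\Big(\sup_{0<\lambda\le1}\frac1\lambda\int_0^\lambda\sigma^2\Big)^{-1/2},\qquad \gamma=\theta\sigma_0\in(0,2].
\]
For an open square $D$, let $h=h^D$ be the continuum Dirichlet GFF, with covariance $-\log|x-y|+O(1)$ locally. Let $h_s(x)$ be its average on the circle of radius $e^{-s}$ about $x$. The chaos measure $Z^D$ is the limit in probability, as $s\to\infty$, of
\begin{equation}\label{eq:Z}
e^{\gamma h_s(x)-\gamma^2s/2}\,dx\quad(\gamma<2),\qquad (2s-h_s(x))e^{2h_s(x)-2s}\,dx\quad(\gamma=2).
\end{equation}
We write $Z$ for $Z^{(0,1)^2}$. Finally, consider a branching Brownian motion (BBM) on the time interval $[0,n]$, started from $0$, with binary branching at rate $2$ and variance $\sigma^2(t/n)\,dt$. Let $\mu_N$ be the median of its maximum at time $n$.

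\begin{theorem}[Limit law]\label{thm:law}
For every profile there are numbers $a_N=\mu_N+O(1)$ such that, for every continuous $f:[0,1]^2\to\R$,
\[
\lim_{N\to\infty}\PP\big(\psi_v\le a_N+f(v/N)\text{ for all }v\in V_N\big)=\E\exp\Big(-\int e^{-\theta f}\,dZ\Big).
\]
In particular, $\max_v\psi_v-a_N$ converges in law.
\end{theorem}

For a step profile, the concave hull of $\lambda\mapsto\int_0^\lambda\sigma^2$ is a polygonal line. Denote its vertices by $0=\lambda^0<\dots<\lambda^m=1$ and its slopes by $\bar\sigma_1^2>\dots>\bar\sigma_m^2$, so that $\theta=2/\bar\sigma_1$. Set
\[
w_l=1+\one\{\sigma(\lambda^{l-1}+)=\bar\sigma_l\}+\one\{\sigma(\lambda^l)=\bar\sigma_l\},
\]
\begin{equation}\label{eq:mN}
m_N=\sum_{l=1}^m\bar\sigma_l\Big(2(\lambda^l-\lambda^{l-1})\log N-\frac{w_l}4\log\log N\Big).
\end{equation}

\begin{theorem}[Explicit centering]\label{thm:step}
For every step profile, $a_N-m_N$ converges. Hence there is $C_\sigma\in(0,\infty)$ such that, for all $x\in\R$,
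\[
\lim_{N\to\infty}\PP\Big(\max_{v\in V_N}\psi_v\le m_N+x\Big)=\E\exp\big(-C_\sigma Z((0,1)^2)\,e^{-2x/\bar\sigma_1}\big).
\]
\end{theorem}

For smooth decreasing profiles, $\mu_N$ is known up to $O(1)$ from \cite[Theorem 1.1]{MZ}. We apply that theorem with time horizon $4n$ and profile $\sigma/2$.

\begin{corollary}\label{cor:airy}
If $\sigma\in C^2[0,1]$ and $\sigma'<0$ on $[0,1]$, then Theorem \ref{thm:law} holds with $\gamma=2$ and
\[
a_N=2n\int_0^1\sigma-2^{-2/3}\alpha_1n^{1/3}\int_0^1\sigma^{1/3}|\sigma'|^{2/3}-\frac{\sigma(1)}2\log n+O(1),
\]
where $-\alpha_1$ is the largest zero of the Airy function.
\end{corollary}

\subsection{Related works and open questions}

For constant $\sigma$, convergence of the maximum is due to Bramson, Ding and Zeitouni \cite{BDZ}, and the description by a random measure to Biskup and Louidor \cite{BL1,BL2}. Arguin and Ouimet \cite{AO} found the term of order $\log N$ in \eqref{eq:mN}. They conjectured that the correction and the law are those of the corresponding branching model.

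Fels \cite{Fels} obtained tightness for step profiles such that, between consecutive vertices, $\int_0^\lambda\sigma^2$ either equals its hull or stays strictly below it. He predicted the general weights $w_l$, and the order $(\log N)^{1/3}$ for strictly decreasing profiles. Fels and Hartung \cite{FH1,FH2} proved convergence of the maximum and of the extremal process when $\int_0^\lambda\sigma^2$ lies strictly below its chord, with $\sigma(0)^2<\int_0^1\sigma^2<\sigma(1)^2$. For step profiles this is a part of the case $m=1$, $w_1=1$. Our results confirm the predictions of \cite{AO} on the maximum and those of \cite{Fels}, with no condition on the hull.

For branching random walks, the centering \eqref{eq:mN} was found up to tight errors by Mallein \cite{Mallein}; see also \cite{FZ,Ouimet}. For BBM, convergence in law is known for two speeds and for weak correlations \cite{BH1,BH2}, and for smooth strictly decreasing profiles \cite{MZ}. Proposition \ref{prop:wave} below gives it for all profiles.

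We do not treat the clusters around the high points. We also do not know whether the $O(1)$ term in Corollary \ref{cor:airy} converges. The same question is left open for BBM in \cite{MZ}.

\section{Outline of proof}

The proof of Theorem \ref{thm:law} never computes the centering. It has three parts.

First, we show that the tail of the BBM maximum, seen from its median, converges to the travelling wave with decay rate $\theta$. A maximum principle bounds the slope of the front in terms of its height. The classical steepness comparison \cite{Bramson} then identifies the limit.

Second, we compare the tails of $\psi$ and of the BBM, up to constants and at all heights. Slepian's inequality is used as in \cite{BZ}. The lower bound is a second moment estimate with Feynman--Kac weights, for which no barrier has to be chosen. The idea that a suitably weighted second moment is always sharp on a tree goes back to \cite{Lyons,BPP}.

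Third, we identify the subsequential limits. As in \cite{BL1,BL2}, they inherit the Markov property of the GFF. The tail bounds show that the intensity of high points is dominated by the rooted measure of the chaos. A zero--one law then forces it to be a multiple of $Z(dx)e^{-\theta y}dy$. This step is in the spirit of the uniqueness theorem of \cite{Shamov}.

For Theorem \ref{thm:step}, we follow the strategy of \cite{BDZ} and compute the far right tail of the maximum. We cut the field shortly before the scale $\lambda^1$ and treat the finer scales, by induction on $m$, as marks attached to the particles of a BBM. The comparison of the second part loses nothing when the relevant marks are rare.

\section{Proofs of the main results}

\subsection{Preliminaries}

The letters $c,C$ denote positive constants that may depend on $\sigma$, and $\zeta,\zeta_1,\dots$ are independent standard Gaussian variables. Extend $\sigma$ by $\sigma_0$ to the negative axis, and put
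\[
J(s,t)=\int_s^t\sigma^2(r/n)\,dr,\quad \rho(v,w)=n-\log(\|v-w\|\vee1),\quad \tau_v=n-\log d(v,\partial R).
\]
By Lemma \ref{lem:cov}, uniformly in $R$ and $v,w\in R^o$, with $\rho=\rho(v,w)$,
\begin{equation}\label{eq:cov}
\Cov(\psi^R_v,\psi^R_w)=J(\tau_v\wedge\rho,\rho)+O(1).
\end{equation}
We use Slepian's inequality in the following form. For a centered Gaussian vector $(X_i)$ with fixed variances, $\PP(\exists i:X_i\ge x_i)$ is non-increasing in the covariances.

Let $t\le t'\le n$, and let $F:\R\to[0,1]$ be non-increasing. Start the BBM from one particle at $0$ at time $t$. Independently for each particle, call a particle at position $z$ at time $t'$ \emph{successful} with probability $F(x-z)$. Let $u^F(t,x)$ be the probability of at least one success. We call $F$ the \emph{datum at time $t'$}. For $t'=n$ and $F=\one_{(-\infty,0]}$ we write $u$, so that $u(0,\mu_N)=1/2$. With $a(t)=\sigma^2(t/n)/2$,
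\begin{equation}\label{eq:kpp}
\partial_tu^F+a\,\partial_x^2u^F+2u^F(1-u^F)=0.
\end{equation}
If $X$ is the motion of one particle, It\^o's formula shows that
\begin{equation}\label{eq:FK}
\exp\Big(2\int_t^s\big(1-u^F(r,x-X_r)\big)dr\Big)u^F(s,x-X_s)\quad\text{is a martingale.}
\end{equation}
By concavity, $F'\le CF$ with $C\ge1$ implies $u^{F'}\le Cu^F$. Moreover, for $s<t$,
\begin{equation}\label{eq:amgm}
u^F(s,x)\ge\E\,\Psi_{t-s}\big(u^F(t,x-\sqrt{J(s,t)}\,\zeta)\big),\qquad \Psi_r(p)=\frac{e^{2r}p}{1+(e^{2r}-1)p}\ge p.
\end{equation}
To see this, condition on the genealogy and use $\prod_{i\le k}q_i\le\frac1k\sum_{i\le k}q_i^k$. The number $k$ of particles at time $t$ is geometric with mean $e^{2(t-s)}$. In particular, $u(t,x)\le2u(s,x)$.

\subsection{Shape of the front}

Consider \eqref{eq:kpp} with $a\equiv\sigma_0^2/2$. For $0<\vartheta\le2/\sigma_0$, let $c_\vartheta=2/\vartheta+\vartheta\sigma_0^2/2$. We use the following facts from \cite[Theorems A and B, and Chapter 3]{Bramson}.
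\begin{itemize}
\item There is a unique decreasing $U_\vartheta:\R\to(0,1)$ with $U_\vartheta(0)=1/2$ such that $U_\vartheta(x+c_\vartheta t)$ is a solution. As $x\to\infty$, $U_\vartheta(x)\sim Ce^{-\vartheta x}$ if $\vartheta<2/\sigma_0$, and $U_\vartheta(x)\sim Cxe^{-\vartheta x}$ if $\vartheta=2/\sigma_0$.
\item For $0<\delta\le1$, the solution with datum $\min(\delta,e^{-\vartheta x})$ converges uniformly to $U_\vartheta$ after recentering.
\item If the difference of two data is $\ge0$ to the left and $\le0$ to the right of some point of $[-\infty,\infty]$, then the difference of the solutions keeps this property.
\end{itemize}
Write $U=U_\theta$.

\begin{proposition}\label{prop:wave}
For all $t,x\in\R$, $u(t,\mu_N+x)\to U(x+c_\theta t)$. For every $\vartheta\in(0,\theta)$, we have $u(0,\mu_N+x)\le C_\vartheta e^{-\vartheta x}$ for all $x$ and all large $N$.
\end{proposition}

\begin{proof}
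Let $p=-\partial_xu\ge0$ and $\mathcal L=\partial_t+a\partial_x^2+2-4u$, so that $\mathcal Lp=0$. It\^o's formula gives the following maximum principle. If $q_+$ is bounded, $\mathcal Lq\ge0$ on $\{q>0\}$, and $q_+\to0$ a.e.\ at the terminal time, then $q\le0$.

\emph{Lower bound on the slope.} Let $\vartheta<\theta$, and choose $\kappa\in(0,1)$ with $2(1+\kappa)\vartheta^2/\theta^2<2-2\kappa$. Put $g=\vartheta u(1-z)$, where $z=A(t)u^\kappa$ and
\[
A(t)=\kappa^{-2}\exp\Big(\kappa\sup_{t'\in[t,n]}\int_t^{t'}\big((1+\kappa)a\vartheta^2-2+2\kappa\big)\Big).
\]
By \eqref{eq:kpp},
\[
\mathcal Lg=\vartheta uz\Big[-\frac{A'}A+2u+2\kappa(1-u)-\frac{2u}z-\kappa(1+\kappa)a\frac{p^2}{u^2}\Big].
\]
We have $-A'/A\ge\kappa((1+\kappa)a\vartheta^2-2+2\kappa)$ and $u/z\le\kappa^2$. On $\{p<g\}$ we also have $p\le\vartheta u$, so the bracket is non-negative there. As $t\uparrow n$, $g_+\to0$ for $x\ne0$. Hence $p\ge g$.

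For fixed $t$ and large $N$, the supremum in $A(t)$ is $0$. Indeed, the integrand is negative up to time $\varepsilon n$, by continuity of $\sigma$ at $0$. For $t'\ge\varepsilon n$, the integral is at most $-ct'+C|t|$, by definition of $\theta$. Thus
\begin{equation}\label{eq:slope}
p\ge\vartheta u(1-\kappa^{-2}u^\kappa).
\end{equation}

\emph{Upper bound on the slope.} Let $\kappa\in(0,1)$ and $t\le n-2$. Since $\mathcal Lp=0$, we have $p(t,x)\le e^2\E p(t+1,x-\sqrt{J(t,t+1)}\,\zeta)$. Gaussian integration by parts, H\"older's inequality and \eqref{eq:amgm} then give $p\le C_\kappa u^{1-\kappa}$.

Let $\vartheta>\theta$. Choose $\kappa$ and $t_0=\lambda n$, with $\lambda<1$, such that $(1-\kappa)\vartheta^2J(0,t_0)/2>2t_0$. Put $g=\vartheta u(1+z)$, where $z=A(t)u^{-\kappa}$ and
\[
A(t)=\frac{C_\kappa}\vartheta\exp\Big(-\kappa\int_t^{t_0}\big((1-\kappa)a\vartheta^2-2\big)\Big).
\]
Then
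\[
\mathcal Lg=\vartheta uz\Big[\frac{A'}A-2u+2\kappa(1-u)-\frac{2u}z-\kappa(1-\kappa)a\frac{p^2}{u^2}\Big]\le0\quad\text{on }\{p>g\}.
\]
Since $p\le g$ at time $t_0$, the same holds at earlier times. For fixed $t$, $A(t)\to0$ as $N\to\infty$.

\emph{The limit.} The functions $u(t,\mu_N+x)$ are locally equicontinuous. Any limit $\bar u$ solves \eqref{eq:kpp} on $\R^2$ with $a\equiv\sigma_0^2/2$, and $0<\bar u<1$ because $\bar u(0,0)=1/2$. By the two bounds, $-\partial_x\log\bar u\le\theta$ everywhere. Also, for each $\vartheta<\theta$ there is $\delta>0$, independent of $t$, such that $-\partial_x\log\bar u\ge\vartheta$ on $\{\bar u\le\delta\}$.

Consequently, $\bar u(t',\cdot)$ crosses any translate of $\min(\delta,e^{-\vartheta x})$ at most once, from above. It crosses any translate of $\min(1,e^{-\theta x})$ at most once, from below. Evolve these data from time $t'$ down to time $t$, with the translates chosen so that the solutions equal $\bar u(t,0)$ at $(t,0)$. Letting $t'\to\infty$, we find that $\bar u(t,\cdot)$ lies between the translates of $U_\vartheta$ and of $U_\theta$ that pass through this point.

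As $\vartheta\uparrow\theta$, $U_\vartheta\to U$ by uniqueness of the wave. So $\bar u(t,\cdot)$ is a translate of $U$ for every $t$, and the equation gives $\bar u(t,x)=U(x+c_\theta t)$. The tail bound now follows from \eqref{eq:slope}.
\end{proof}

\subsection{Comparison with branching Brownian motion}

We use two auxiliary fields on a time interval $[t,t']$.

If $t'-t=j\log2$, the \emph{tree field} is indexed by $z\in\{0,\dots,2^j-1\}^2$. For $1\le i\le j$, each dyadic square of side $2^i$ carries an independent centered Gaussian variable of variance $J(t'-i\log2,t'-(i-1)\log2)$. The value $Y_z$ is the sum over the squares containing $z$.

Given points $x_z\in\R^2$, $z\in I$, the \emph{finite-range field} is $X_z(s)=\int_t^s\sigma(r/n)\,dW_z(r)$. Here the $W_z$ are Brownian motions with
\[
d\langle W_z,W_{z'}\rangle_r=k(e^r(x_z-x_{z'}))\,dr,\qquad k(x)=(1-|x_1|)_+(1-|x_2|)_+.
\]
Let $\rho_{zz'}$ be the point of $[t,t']$ closest to $-\log\|x_z-x_{z'}\|$. The two processes have independent increments after time $\rho_{zz'}$, and
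\[
\Cov(X_z(t'),X_{z'}(t'))=J(t,\rho_{zz'})+O(1).
\]

\begin{lemma}\label{lem:marks}
Let $\Xi_z\in[-\infty,\infty)$ be marks, independent of the field, with $\PP(\Xi_z\ge\cdot)\le F$.

(a) If the marks are independent, then $\PP(\max_z(Y_z+\Xi_z)\ge x)\le4u^{F/4}(t,x)$.

(b) Let $M\ge1$ satisfy $\#\{z'\ne z:\rho_{zz'}\ge s\}\le Me^{2(t'-s)}$ for all $z$ and all $s\in[t,t']$. Suppose that $4MF\le1$, that $\PP(\Xi_z\ge\cdot)\ge(1-\eta)F$, and that $\PP(\Xi_z\ge x,\Xi_{z'}\ge x')\le F(x)F(x')$ for $z\ne z'$. Then
\[
\PP\big(\max_z(X_z(t')+\Xi_z)\ge x\big)\ge\frac{(1-\eta)^2}{1+8M\sup F}\,|I|e^{-2(t'-t)}\,\frac{u^{4MF}(t,x)}{4M}.
\]
\end{lemma}

\begin{proof}
(a) One generation of the tree applies the map $p\mapsto1-(1-p)^4$ to the tail function, followed by a Gaussian convolution. Since
\[
1-(1-p)^4\le p(4-3p)\le4\Psi_{\log2}(p/4),
\]
the claim follows from \eqref{eq:amgm} by induction on $j$.

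(b) Let $\tilde u_s=u^{4MF}(s,x-X_z(s))$ and $\omega_s=\exp(-2\int_t^s\tilde u_r\,dr)$. By \eqref{eq:FK}, $f_s=e^{-2(t'-s)}\omega_s\tilde u_s/(4M)$ is a martingale, with $f_{t'}=\omega_{t'}F(x-X_z(t'))$. Its initial value $f_t$ is deterministic. Showing the dependence on $z$, put
\[
\mathcal N=\sum_z\omega^z_{t'}\one\{X_z(t')+\Xi_z\ge x\}.
\]
Then $\E\mathcal N\ge(1-\eta)|I|f_t$.

Each diagonal term of $\E\mathcal N^2$ is at most $\E[f_{t'}\omega_{t'}]$. The term of a pair $z\ne z'$, with $\rho=\rho_{zz'}$, is at most
\[
\E[f^z_{t'}f^{z'}_{t'}]=\E[f^z_\rho f^{z'}_\rho]\le\E f_\rho^2.
\]
Fix $z$. The points $z'$ with $\rho>t'-1$ contribute at most $e^2M(\sup F)f_t$. Since $\E f_s^2$ is non-decreasing, the other points contribute at most
\[
e^2M\int_t^{t'}e^{2(t'-s)}\E f_s^2\,ds=\frac{e^2}4\,\E\Big[f_{t'}\int_t^{t'}\omega_s\tilde u_s\,ds\Big]\le\E[f_{t'}(1-\omega_{t'})].
\]
Hence $\E\mathcal N^2\le|I|f_t(1+8M\sup F)$. Now use $\PP(\mathcal N>0)\ge(\E\mathcal N)^2/\E\mathcal N^2$.
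\end{proof}

\begin{proposition}\label{prop:comp}
For each $C_0$ there is $C$ with the following property. Let $t\le n$, and let $S\subset R^o$ have diameter at most $e^{n-t}$, with $|\tau_v-t|\le C_0$ on $S$. Then, for all $x$,
\[
\PP(\max_S\psi^R\ge x)\le Cu(t-C,x).
\]
If moreover $S$ is a lattice square of side at least $e^{n-t}/C_0$ and $t\le n-C$, then $\PP(\max_S\psi^R\ge x)\ge C^{-1}u(t+C,x)$.
\end{proposition}

\begin{proof}
By \eqref{eq:cov}, on $S$ we have
\[
\Var\psi^R_v=J(t,n)+O(1),\qquad \E(\psi^R_v-\psi^R_w)^2=2J(\rho(v,w),n)+O(1).
\]
Take the tree field ending at time $n$, with $\lceil(n-t)/\log2\rceil+k+1$ generations. Embed $S$ in its index set by $v\mapsto2^k(v-v_0)$. The squared increments of the tree field are then at least $2J(\rho(v,w)-(k-1)\log2,n)$.

For large $k$, we can match the variances by adding $b_v\zeta$ to $\psi^R_v$, with $b_v\ge0$. The bound $(b_v-b_w)^2\le|b_v^2-b_w^2|\le C$ does not depend on $k$. So, for large $k$, the tree field has the larger increments. Slepian's inequality, Lemma \ref{lem:marks}(a) with zero marks, and $\PP(\zeta\ge0)=1/2$ give the upper bound.

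For the lower bound, take the finite-range field on $[t+C,n]$, with $x_z=z/N$ and $z\in\{0,\dots,\lfloor e^{n-t-C}\rfloor\}^2$. Embed its index set in $S$ by $z\mapsto v_0+kz$. Choose $k$ large, and then $C$ large. After adding $b_z\zeta$ to $X_z(n)$ to match the variances, this field has smaller increments than $\psi^R$. Apply Slepian's inequality and Lemma \ref{lem:marks}(b) with $M=9$. The marks are independent, equal to $0$ with probability $1/36$ and to $-\infty$ otherwise.
\end{proof}

\begin{lemma}\label{lem:bdry}
For every $y$ and all small $\varepsilon>0$,
\[
\limsup_{N\to\infty}\PP\big(\exists v\in V_N:d(v,\partial V_N)\le\varepsilon N,\ \psi_v\ge\mu_N+y\big)\le C\varepsilon.
\]
\end{lemma}

\begin{proof}
Choose $y_0$ with $U(y_0)<1/8$. By \eqref{eq:amgm}, for $r_0(y)\le r\le n$ and large $N$,
\[
\tfrac18\ge u(0,\mu_N+y_0)\ge\tfrac14\Psi_r(u(r,\mu_N+y)).
\]
Hence $u(r,\mu_N+y)\le e^{-2r}$. The case $r=n$ gives $\mu_N+y>0$, which takes care of $\partial V_N$. The layer $\{j-1<\tau_v\le j\}$ is covered by $Ce^j$ sets to which Proposition \ref{prop:comp} applies with $t=j\wedge n$. It therefore contributes at most $Ce^{-j}$. Sum over $j\ge\log(1/\varepsilon)$.
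\end{proof}

\subsection{The limit law}

We need the following facts about the chaos; see \cite{DS,DRSV1,DRSV2} and \cite[Theorem 1.1 and Section 2]{Powell}. The limit \eqref{eq:Z} exists, has no atoms and charges every open set. When $\gamma=2$, we have $e^{2h_s-2s}dx\to0$, and $h_s(x)-2s$ is a.s.\ bounded above, uniformly over large $s$ and over $x$ in a compact set. It follows from \eqref{eq:Z} that, for squares $B\subset D$,
\begin{equation}\label{eq:weyl}
Z^D=e^{\gamma(h^D-h^B)}Z^B\quad\text{on }B.
\end{equation}
We also need the following consequence:
\begin{equation}\label{eq:null}
\text{a deterministic Borel set $E\subset D$ with $Z^D(E)=0$ a.s.\ is Lebesgue-null.}
\end{equation}
Indeed, we may assume that $E$ lies in a small square well inside $D$. By \eqref{eq:weyl} and translation, $Z^D(E+z)=0$ a.s.\ for each small $z$. Integrating over $z$ gives $|E|=0$, since $Z^D$ charges open sets.

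For an open square $D$ with rational corners, let $D_N=N\overline D\cap\Z^2$. Define $\chi^D_N(v/N)=\psi^{D_N}_v-\mu_N$, and $\chi_N^D=-\infty$ elsewhere. We view $\chi_N^D$ as an upper semicontinuous function on $D$. These functions form a compact metrizable space, in which $\chi_k\to\chi$ means
\[
\limsup_k\sup_K\chi_k\le\sup_K\chi\ \ (K\text{ compact}),\qquad \liminf_k\sup_O\chi_k\ge\sup_O\chi\ \ (O\text{ open});
\]
see \cite{Vervaat}. The rescaled field $\phi^{D_N}$ converges in law to $h^D$, and its harmonic parts converge locally uniformly \cite{Biskup}.

Fix a subsequence along which $(\phi^{D_N},\chi^D_N)$ converges in law to a pair $(h^D,\chi^D)$ for every such $D$. The limits have three properties.
\begin{itemize}
\item[(M)] Let $B_1,\dots,B_k\subset D$ be disjoint and $\Phi=h^D-\sum_ih^{B_i}$. Then $\chi^D=\chi^{B_i}+\sigma_0\Phi$ on $B_i$, where $\Phi$ and the pairs $(h^{B_i},\chi^{B_i})$ are independent.
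\item[(T)] The law of $(h^D,\chi^D)$ is covariant under rational translations.
\item[(U)] Let $b$ be a closed square of side $e^{-s}$, and let $3b$ be the concentric open square three times as large. Then $\PP(\sup_b\chi^{3b}>y)\le CU(y+c_\theta s-C)$ and $\PP(\sup_b\chi^{3b}\ge0)>0$.
\end{itemize}
Property (M) is Lemma \ref{lem:markov}. Property (T) follows from the same lemma, applied to rectangles that differ by $O(1)$ rows and columns. Property (U) follows from Propositions \ref{prop:wave} and \ref{prop:comp}.

Let $\Pi^D$ be the counting measure of the set $\{(x,\chi^D(x)):\chi^D(x)>-\infty\}$.

\begin{proposition}\label{prop:cox}
There is $\mathfrak c\in(0,\infty)$, the same for all $D$, such that given $h^D$, $\Pi^D$ is a Poisson process with intensity $\mathfrak c\,Z^D(dx)\,\theta e^{-\theta y}dy$.
\end{proposition}

Fix $D$ and drop it from the notation. We regard $h$ as an element of $\Omega=H^{-1/2}(D)$. An element of $\Omega$ is a measurable function of its restriction to the complement of any point. Put
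\[
\Lambda_y(dx)=\E[\Pi(dx\times(y,\infty))\mid h].
\]
Let $K$ be an open set with compact closure in $D$, and let $e^{-s_0}<d(K,\partial D)$. For $x\in K$, $s\ge s_0$ and $\beta\ge1$, define
\[
M_s(x)=e^{\gamma h_s(x)-\gamma^2s/2}\times
\begin{cases}1,&\gamma<2,\\ (2s+\beta-h_s(x))\one\{h_r(x)<2r+\beta,\ s_0\le r\le s\},&\gamma=2.\end{cases}
\]
This is a martingale in $s$. Let $Q_x$ be the finite measure on $\Omega$ that equals $M_s(x)\cdot\PP$ on the field outside the disc of radius $e^{-s}$ about $x$, for every $s\ge s_0$.

This measure can be described explicitly. Let $h^\dagger$ consist of $h$ outside the disc of radius $e^{-s_0}$, together with $h$ minus its circle averages about $x$ inside that disc. Under $Q_x$, the law of $h^\dagger$ is absolutely continuous with respect to its law under $\PP$. Given $h^\dagger$, the process $(h_s(x))_{s\ge s_0}$ is a Brownian motion with drift $\gamma$ if $\gamma<2$. If $\gamma=2$, it is $2s+\beta$ minus a three-dimensional Bessel process.

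Let $\mathcal G_\beta=\{h_s(x)\le2s+\beta-1\text{ for all }x\in K,\ s\ge s_0\}$ if $\gamma=2$, and $\mathcal G_\beta=\Omega$ otherwise. Then $\PP(\mathcal G_\beta)\to1$ as $\beta\to\infty$.

\begin{lemma}\label{lem:dom}
On $K\times\Omega$, we have $\one_{\mathcal G_\beta}\,(\Lambda_y+Z)(dx)\,\PP(dh)\le C_y\,dx\,Q_x(dh)$.
\end{lemma}

\begin{proof}
By the monotone class theorem, it suffices to test on sets $A\times E$. Here $A$ is a half-open dyadic square with $\overline{3A}\subset K$, and $E$ depends only on $h$ outside $3A$. Fix $t\ge s_0$ such that the discs of radius $e^{-t}$ about the points of $2A$ lie in $3A$. For $Z$, the bound follows from \eqref{eq:Z} and Fatou's lemma, because $\E[\one_EM_s(x)]=Q_x(E)$ for $s\ge t$ and $x\in2A$.

Let $b\subset A$ be a dyadic square of small side $\delta$. Let $z\in b$ and $e^{-s}=4\delta$. Put $\Phi=h-h^{3b}$ and $\mathcal R=\sup_b\Phi-h_s(z)$. The averages $(h_r(z))_{r\le s}$ and the event $E$ are determined by $\Phi$. We use (M), (U), and the identities $\theta\sigma_0=\gamma$ and $\theta c_\theta=2+\gamma^2/2$. They give
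\[
\PP(\mathcal G_\beta,\ \sup_b\chi>y\mid\Phi)\le C_y|b|\,M_s(z)(1+|\mathcal R|)e^{\gamma\mathcal R}.
\]

Let $\Delta$ be the disc of radius $e^{-t}$ about $z$. Write $h=h^\Delta+H$, with $H$ harmonic in $\Delta$. The oscillation of $H$ on $b$ exceeds $1$ with probability at most $Ce^{-c/\delta^2}=o(|b|)$. When it does not,
\[
|\mathcal R|\le1+|\mathcal R'|,\qquad\text{where }\mathcal R'=\sup_b\big(h^\Delta-h^{3b}-h^\Delta_s(z)\big).
\]
The function under the supremum is harmonic in $3b$ and has bounded variance on $2b$. So $\mathcal R'$ has Gaussian tails, uniformly in $\delta$. This function is independent of $H$. It is also uncorrelated with $h^\Delta_r(z)$ for $t\le r\le s$, since both $h^\Delta-h^{3b}$ and $h^\Delta_s(z)$ have covariance $r-t$ with it. Hence $\mathcal R'$ is independent of $\one_EM_s(z)$, and
\[
\PP(E\cap\mathcal G_\beta,\ \sup_b\chi>y)\le C_y|b|\,Q_z(E)+o(|b|).
\]
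Average over $z\in b$ and sum over $b$. Since
\[
\Pi(A\times(y,\infty))\le\liminf_{\delta\to0}\#\{b\subset A:\sup_b\chi>y\},
\]
Fatou's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:01}
The germ $\sigma$-field of $h$ at $x$ is trivial under $Q_x$.
\end{lemma}

\begin{proof}
It is trivial under $\PP$, because functions vanishing near $x$ are dense in $H^1_0(D)$. Let $E$ be a germ event. For fixed $h^\dagger$, the section of $E$ is a tail event of $(h_s(x))_s$. For Brownian motion with drift and for the Bessel process, copies with different starting points can be coupled so that they meet. So a tail event has probability $0$ or $1$, independently of the starting point. The probability of the section is therefore a function of the germ of $h^\dagger$ at $x$. This function is constant $\PP$-a.s., and hence $Q_x$-a.e.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cox}]
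By Lemma \ref{lem:dom}, $\Lambda_y$ is a.s.\ locally finite. By (M) and \eqref{eq:weyl}, for a dyadic square $b$, the variables $\Lambda_y(b)$ and $Z(b)$ have versions that depend only on $h$ restricted to $3b$. Using these versions, put
\[
q(x,h)=\limsup_{k\to\infty}\frac{\Lambda_y(b_k(x))}{(\Lambda_y+Z)(b_k(x))},
\]
where $b_k(x)$ is the dyadic square of side $2^{-k}$ containing $x$, and $0/0=0$. Almost surely, $q$ is the density of $\Lambda_y$ with respect to $\Lambda_y+Z$.

The function $q(x,\cdot)$ is measurable for the germ $\sigma$-field at $x$. By Lemma \ref{lem:01}, it is $Q_x$-a.e.\ equal to a constant $q(x)$. This constant does not depend on $\beta$, since $Q_x$ increases with $\beta$. Lemma \ref{lem:dom} now gives $\Lambda_y=q(x)(\Lambda_y+Z)$ a.s. The deterministic set $\{q=1\}$ is $Z$-null. So it is Lebesgue-null by \eqref{eq:null}, and $\Lambda_y$-null by Lemma \ref{lem:dom}. Therefore
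\[
\Lambda^D_y(dx)=F^D(x,y)\,Z^D(dx)
\]
with a deterministic function $F^D$. Using rational $y$ and \eqref{eq:null}, we can take $F^D$ non-increasing and right-continuous in $y$.

Let $B\subset D$ be a smaller square and $\Phi=h^D-h^B$. By (M) and \eqref{eq:weyl}, for $Z^B$-a.e.\ $x$ and all $y$,
\[
F^D(x,y)e^{\gamma\Phi(x)}=F^B(x,y-\sigma_0\Phi(x)).
\]
Since $\Phi$ is independent of $Z^B$, \eqref{eq:null} shows that this holds for Lebesgue-a.e.\ $x$. The variable $\Phi(x)$ is a non-degenerate Gaussian. It follows that $e^{\theta y}F^D(x,y)$ and $e^{\theta y}F^B(x,y)$ both equal a function $\mathfrak c(x)$ that does not depend on $y$. By (T), $\mathfrak c(x)$ is invariant under rational translations, so it is a.e.\ constant. The constant is positive by (U).

By (M), given $h$, the restrictions of $\Pi$ to disjoint open dyadic squares are independent. By Lemma \ref{lem:dom}, $\Pi$ has no points above the dyadic lines. Let $E$ be a Borel subset of $K\times(y,\infty)$. Then
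\[
\PP(\Pi(E)=0\mid h)=\prod_b(1-p_b),\qquad p_b=\PP\big(\Pi(E\cap(b\times\R))\ge1\mid h\big).
\]
As the squares $b$ are refined, $\sum_bp_b$ increases to $\E[\Pi(E)\mid h]$. Also $\max_bp_b\to0$, because $Z$ has no atoms. So the void probabilities of the simple point process $\Pi$ are those of the stated Poisson process.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
By Proposition \ref{prop:cox} and Lemma \ref{lem:bdry}, along our subsequence,
\[
\PP\big(\psi_v\le\mu_N+f(v/N)\text{ for all }v\big)\to\E\exp\Big(-\mathfrak c\int e^{-\theta f}dZ\Big).
\]
The same two results show that the maximum is tight, so $Z$ has finite mass. Define $a_N$ as the quantile of $\max_v\psi_v$ of order $\E\exp(-Z((0,1)^2))$. Along the subsequence, $a_N-\mu_N\to\theta^{-1}\log\mathfrak c$. Every sequence has such a subsequence, which proves the theorem.
\end{proof}

The proof gives slightly more, and we will use this below:
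\begin{equation}\label{eq:joint}
(\phi^{D_N},\psi^{D_N}-a_N)\text{ converges in law for every }D,
\end{equation}
with the limit given by Proposition \ref{prop:cox} for $\mathfrak c=1$.

\subsection{The centering for step profiles}

We prove Theorem \ref{thm:step} by induction on $m$. Put
\[
T=\lambda^1n,\quad\sigma_-=\sigma(\lambda^1),\quad\kappa_0=\one\{\sigma_0=\bar\sigma_1\},\quad\kappa_1=\one\{\sigma_-=\bar\sigma_1\},\quad w=1+\kappa_0+\kappa_1.
\]
Note that $\kappa_0=1$ if and only if $\gamma=2$. Let $m'$ be the sum of the terms $l\ge2$ in \eqref{eq:mN}.

If $m\ge2$, the restriction of $\sigma$ to $(\lambda^1,1]$ defines, after rescaling, a step profile $\sigma'$ for the size $N'=N^{1-\lambda^1}$. Its hull has $m-1$ segments, and its exponent is $2/\bar\sigma_2>\theta$. By the induction hypothesis and Proposition \ref{prop:wave}, there is $\theta'>\theta$ such that
\begin{equation}\label{eq:ind}
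u(T,m'+x)\le Ce^{-\theta'x},\qquad u(T,m'-C)\ge1/2.
\end{equation}
For $m=1$ this is trivial.

We change coordinates. For $0\le t\le T$, put
\[
L(t)=\frac{2t}\theta+\frac\theta2J(0,t),\qquad g(t)=L(t)-\theta J(0,t),\qquad x(t,\xi)=m'+L(T)-L(t)+\xi.
\]
The function $g$ is non-negative and piecewise linear, and it vanishes at $0$ and $T$. Its first slope vanishes if and only if $\kappa_0=1$, and its last slope if and only if $\kappa_1=1$. With $\delta_N=\frac w{2\theta}\log n$, we have $m_N+y=x(0,y-\delta_N)$. Define
\[
H^F(t,\xi)=e^{\theta\xi}u^F(t,x(t,\xi)),
\]
and write $H$ for the function obtained from $u$.

Start the BBM at time $t$ and fix $\xi$. To a particle at position $X_s$ attach the coordinate $\xi_s$ defined by $x(s,\xi_s)=x(t,\xi)-X_s$. The many-to-one formula and Girsanov's theorem give
\begin{equation}\label{eq:mto}
\E\sum_{\text{particles at time }s}\Upsilon((\xi_r)_{r\le s})=\mathbf E\big[e^{\theta(\xi_s-\xi)}\,\Upsilon((\xi_r)_{r\le s})\big].
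\end{equation}
Under $\mathbf P$, the process $\xi_s-\xi-g(s)+g(t)$ is a centered Brownian motion with variance $J(t,s)$. The formula also holds when $s$ is replaced by a bounded stopping time.

Fix $\varepsilon_0>0$ such that $6\varepsilon_0n<T$ and the variance is constant on the first and on the last $3\varepsilon_0n$ time units of $[0,T]$. We call a datum $F$ at time $T-r$ \emph{admissible} if $F\le C_0u(T-r-C_0,\cdot)$, for a fixed constant $C_0$.

\begin{lemma}\label{lem:H}
Let $F$ be admissible at time $T-r$, and let $2\le r\le s\le2\varepsilon_0n$. Then $\tilde H=H^F(T-s,\cdot)$ satisfies
\[
\sup\tilde H\le Cs^{-1/2},\qquad\int\tilde H\le C,\qquad\int\xi_+\tilde H\le Cs,\qquad\tilde H(\xi)\le C_se^{-c|\xi|}.
\]
If $\kappa_1=0$, then $\int_{\xi<0}\tilde H\le Ce^{-cs}$. If $\kappa_1=1$, then $\tilde H(\xi)\le C_As^{-3/2}\log^2s$ for $|\xi|\le A\log s$.
\end{lemma}

\begin{proof}
We have $u^F(T-s,\cdot)\le C_0u(T-s-C_0,\cdot)$, so it is enough to treat $H$. By \eqref{eq:ind}, $H(T,\xi)\le Ce^{-c|\xi|}$. By \eqref{eq:mto}, $H(T-s,\xi)\le\mathbf EH(T,\xi_T)$, where $\xi_T$ is Gaussian with mean $\xi-g(T-s)$ and variance $\sigma_-^2s$. This gives all the claims but the last.

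For the last one, kill the particles at $-A'\log s$, with $A'$ large. By \eqref{eq:mto}, the killed particles contribute at most $s^{-\theta A'}$ to $H$. The others contribute at most $Cs^{-3/2}\log^2s$, because Brownian motion killed at $0$ has transition density at most $Czz's^{-3/2}$.
\end{proof}

Put $t_1=\varepsilon_0n$, $t_2=T-\varepsilon_0n$ and $t_3=T-2\varepsilon_0n$. For $y\ge1$, we use two barriers.
\begin{itemize}
\item The barrier $\mathfrak b^-$ equals $-\delta_N$ on $[0,t_1)$, $n^{1/4}$ on $[t_1,t_2]$, and $0$ on $(t_2,T]$.
\item The barrier $\mathfrak b^+$ equals $-\delta_N-\sqrt y$, except that it is $0$ on $[t_3,T]$ when $\kappa_1=1$.
\end{itemize}
Let $q^\pm(t,\xi;t',\xi')$ be the transition density under $\mathbf P$ of the process killed when it is at or below $\mathfrak b^\pm$.

\begin{lemma}\label{lem:kernel}
For $t\le t_1$ and $t'\ge t_2$, we have
\begin{equation}\label{eq:qbound}
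q^\pm(t,\xi;t',\xi')\le Cn^{-w/2}(\xi-\mathfrak b^\pm(0))^{\kappa_0}(\xi'_+)^{\kappa_1}.
\end{equation}
There are $K_*,c_0,c_1>0$ with the following property. Let $k_i(z)=z_+$ if $\kappa_i=1$, and $k_i(z)=1-e^{-c_iz_+}$ otherwise. Then, locally uniformly in $r$ and $\xi$,
\begin{align*}
n^{w/2}q^-(0,y-\delta_N;T-r,\xi)&\to K_*k_0(y)k_1(\xi),\\
n^{w/2}q^+(0,y-\delta_N;T-r,\xi)&\to K_*k_0(y+\sqrt y)\,\xi_+^{\kappa_1}.
\end{align*}
Here $\xi_+^0$ means $1$.
\end{lemma}

\begin{proof}
Split the time interval at $t+\varepsilon_0n$ and $t'-\varepsilon_0n$. The middle kernel is at most $Cn^{-1/2}$. If $\kappa_0=1$, the first piece is survived with probability at most $C(\xi-\mathfrak b^\pm(0))/\sqrt n$. The last piece is treated in the same way by time reversal. This proves \eqref{eq:qbound}.

For the limits, consider an interval on which the variance and the barrier are constant, with total variance $V$. Given the distances $z,z'>0$ to the barrier at its endpoints, the survival probability is $1-e^{-2zz'/V}$. Write the positions at times $t_1$ and $t_2$ as $g(t_1)+\sqrt n\,x$ and $g(t_2)+\sqrt n\,x'$.

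The kernel on $[0,t_1]$, multiplied by $n^{(1+\kappa_0)/2}$, converges in $L^1(dx)$ to $k_0(z)\varrho_0(x)$. Here $z$ is the initial distance to the barrier. The function $\varrho_0$ is a Gaussian density if $\kappa_0=0$, and a multiple of $x_+$ times a Gaussian density if $\kappa_0=1$. The same holds for the kernel on $[t_2,T-r]$, with $k_1$ and the final distance to the barrier. For $\mathfrak b^+$ and $\kappa_1=0$, that distance tends to infinity.

The middle kernel, multiplied by $\sqrt n$, is bounded. It is a finite-dimensional Gaussian integral of survival factors of the above form, so it converges a.e.\ by dominated convergence. The limit is the same for both barriers, since they are $o(\sqrt n)$, and it is positive for $x,x'>0$. Integrating over $x$ and $x'$ gives the result.
\end{proof}

For a datum $F$ at time $T-r$, put $\|F\|=\int_0^\infty\xi^{\kappa_1}H^F(T-r,\xi)\,d\xi$. We write $o_r(1)$ for a quantity that tends to $0$ as $r\to\infty$, uniformly in large $N$.

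\begin{proposition}\label{prop:tail}
Let $F$ be admissible at time $T-r$. We allow $F$ to depend on $N$, and $r$ to vary with $N$ in an interval of bounded length. Then
\[
\limsup_{y\to\infty}\limsup_{N\to\infty}\Big|y^{-\kappa_0}e^{\theta y}u^F(0,m_N+y)-K_*\|F\|\Big|=o_r(1).
\]
Moreover, $\mu_N-m_N$ is bounded.
\end{proposition}

\begin{proof}
The initial coordinate is $\xi_0=y-\delta_N$, and $e^{-\theta\xi_0}=n^{w/2}e^{-\theta y}$. Let $\mathcal N^\pm$ be the number of successful particles that stay above $\mathfrak b^\pm$. By \eqref{eq:mto} and Lemmas \ref{lem:H} and \ref{lem:kernel}, $y^{-\kappa_0}e^{\theta y}\E\mathcal N^\pm$ equals $K_*\|F\|+o_r(1)$, up to a term that vanishes as $N\to\infty$ and then $y\to\infty$.

\emph{Upper bound.} By \eqref{eq:mto}, some particle reaches $-\delta_N-\sqrt y$ with probability at most $e^{-\theta(y+\sqrt y)}$, which is negligible. This settles the case $\kappa_1=0$.

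If $\kappa_1=1$, let $\tau$ be the killing time. The remaining successes have probability at most
\[
n^{w/2}e^{-\theta y}\,\mathbf E[H^F(\tau,\xi_\tau);\ t_3\le\tau\le T-r].
\]
On $\{t_3\le\tau\le t_2\}$ we have $H^F\le Cn^{-3/2}\log^2n$, and $\mathbf P(\tau>t_1)\le C(y/\sqrt n)^{\kappa_0}$. Since $w-\kappa_0=2$, this part tends to $0$ as $N\to\infty$. For $t\ge t_2$, \eqref{eq:qbound} gives $\mathbf P(t<\tau\le t+1)\le Cn^{-w/2}y^{\kappa_0}$. So the rest is at most
\[
Cy^{\kappa_0}e^{-\theta y}\sum_{s\ge r-1}s^{-3/2}\log^2(s+1)=o_r(1)\,y^{\kappa_0}e^{-\theta y}.
\]

\emph{Lower bound.} Put $I(t,\xi)=\int q^-(t,\xi;T-r,\xi')H^F(T-r,\xi')\,d\xi'$. Splitting pairs of particles at their branching time gives
\[
\E[\mathcal N^-(\mathcal N^--1)]=4n^{w/2}e^{-\theta y}\int_0^{T-r}\!\!\int q^-(0,\xi_0;t,\xi)\,e^{-\theta\xi}I(t,\xi)^2\,d\xi\,dt.
\]
Brownian motion with constant drift, killed at $0$, has Green function $\mathsf G(z,z')\le C(z\wedge z')$. If the drift is positive, then $\mathsf G(z,z')\to0$ as $z\to\infty$. We treat three ranges of $t$.

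By \eqref{eq:qbound}, the times $t<t_1$ contribute at most
\[
Ce^{-\theta y}\|F\|^2\int_0^\infty\mathsf G(y,z)z^{2\kappa_0}e^{-\theta z}\,dz.
\]
For fixed $r$, this is $o(y^{\kappa_0}e^{-\theta y})$ as $y\to\infty$.

The times in $[t_1,t_2]$ contribute at most $n^Ce^{-\theta n^{1/4}}$.

For $t>t_2$, Lemma \ref{lem:H} gives $I\le Cr^{-1/2}$ and $\int I(t,\xi)\,dt\le C\xi$. By \eqref{eq:qbound}, these times contribute at most $Cr^{-1/2}y^{\kappa_0}e^{-\theta y}$.

The inequality $\PP(\mathcal N^-\ge1)\ge\E\mathcal N^--\E[\mathcal N^-(\mathcal N^--1)]$ now proves the first claim.

For the second claim, take $F=u(T-2,\cdot)$, so that $u^F=u$. The upper bound gives $\mu_N\le m_N+C$. By \eqref{eq:ind} and \eqref{eq:amgm}, $\int k_1H(T-2,\cdot)\ge c$. Hence, for a large fixed $y$, the ratio $(\E\mathcal N^-)^2/\E(\mathcal N^-)^2$ stays bounded away from $0$, and so does $u(0,m_N+y)$. Proposition \ref{prop:wave} then gives $m_N\le\mu_N+C$.
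\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:step}]
Fix a small $\eta>0$. Let $A$ be the closed square centered at $(\frac12,\frac12)$ with a small side $\alpha=\alpha(\eta)$. Put $p_N(y)=\PP(\max_{NA}\psi\ge m_N+y)$ and
\[
P^+=\limsup_{y\to\infty}\limsup_{N\to\infty}\frac{p_N(y)}{y^{\kappa_0}e^{-\theta y}},\qquad
P^-=\liminf_{y\to\infty}\liminf_{N\to\infty}\frac{p_N(y)}{y^{\kappa_0}e^{-\theta y}}.
\]
By Propositions \ref{prop:wave}, \ref{prop:comp} and \ref{prop:tail}, $0<P^-\le P^+<\infty$, and $a_N-m_N$ is bounded. Along a subsequence on which $a_N-m_N\to d$, \eqref{eq:joint} and Proposition \ref{prop:cox} give
\[
p_N(y)\to1-\E\exp(-e^{\theta(d-y)}Z(A)).
\]
So any two limit points $d,d'$ satisfy $e^{\theta|d-d'|}\le P^+/P^-$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
P^+\le(1+C\sqrt\eta)P^-.
\end{equation}
Below, $C$ and $O(\cdot)$ do not depend on $\eta$, whereas $C_\eta$ and $o_r(1)$ may.

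\smallskip
\emph{Step 1: decomposition of the field.} Let $r$ be large, with $e^r$ an integer, and put $\ell=\lfloor e^rN'\rfloor$. A translate of the grid of mesh $\ell$ divides $\Z^2$ into square \emph{tiles} $B$, which share their boundaries. We keep only the tiles that meet $NA$.

In the unit square, fix finitely many disjoint closed squares of side at most $\varepsilon=\varepsilon(\eta)$. We take them at distance at least $\eta/10$ from the boundary, with total area at least $1-\eta$. Their images in the tiles are called \emph{cells} and are denoted by $b$.

Let $\mathcal F$ be generated by $\phi$ outside the interiors of the tiles. For $v$ in a cell of $B$, and $z_B$ a lattice point nearest the center of $B$, put
\[
\Gamma_v=\sigma_-\E[\phi_v\mid\mathcal F]+\sum_{\lambda_i<\lambda^1}(\sigma_i-\sigma_{i+1})\,\E[\phi_{z_B}(\lambda_i)\mid\mathcal F].
\]
The fields $\psi^B$ are independent of each other and of $\Gamma$. Since $[v]_{\lambda^1}\subset B$,
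\[
\psi_v-\psi^B_v-\Gamma_v=\sum_{\lambda_i<\lambda^1}(\sigma_i-\sigma_{i+1})\big(\phi_v(\lambda_i)-\E[\phi_{z_B}(\lambda_i)\mid\mathcal F]\big).
\]
The right side has variance $O(N^{-c})$ for fixed $r$. Indeed, Lemma \ref{lem:reg}(b) lets us replace $v$ by $z_B$. The harmonic measure that defines $\phi_{z_B}(\lambda_i)$ gives mass at most $C\ell/N^{1-\lambda_i}$ to each tile, and the fields $\phi^B$ are independent with variance $O(n)$. So the right side tends to $0$ in probability, uniformly in $v$. Ignoring it costs a factor $1+O(\eta)$ in $P^\pm$.

For $\alpha,\varepsilon$ small and $r,N$ large, we have
\begin{align}
\Cov(\Gamma_v,\Gamma_w)&=J\big(0,\rho(v,w)\wedge(T-r)\big)+O_\eta(1),\label{eq:G1}\\
\Var(\Gamma_v-\Gamma_w)&\le C_\eta\|v-w\|^2/\ell^2\qquad(v,w\in b),\label{eq:G2}\\
\Var\Gamma_v&=J(0,T-r)+e_b+O(\eta)\qquad(v\in b).\label{eq:G3}
\end{align}
Here $e_b\in[0,C_\eta]$ depends only on the position of $b$ in the unit square. The first line is \eqref{eq:cov}, applied to $\psi$ and $\psi^B$. The second is Lemma \ref{lem:reg}(a).

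For the third line, use
\[
\Var\psi_v=\sum_i\sigma_i^2\big(G_{[v]_{\lambda_{i-1}}}(v,v)-G_{[v]_{\lambda_i}}(v,v)\big),\qquad[v]_0=V_N,
\]
and subtract the same formula for $\psi^B_v$. In a large square $R$, $G_R(v,v)$ is the logarithm of the conformal radius seen from $v$, plus a constant, plus $o(1)$ \cite{Biskup}. This gives \eqref{eq:G3}, with $e_b$ equal to $\sigma_-^2$ times the logarithm of the ratio of the conformal radii at the centers of the tile and of the cell.

\smallskip
\emph{Step 2: the marks.} For the cells of one tile, put
\[
\Xi_b=\max_b\psi^B,\qquad\hat\Xi_b=\Xi_b-x(T-r,0),\qquad H_b(\xi)=e^{\theta\xi}\PP(\hat\Xi_b\ge\xi),
\]
\[
\Theta_N=\sum_be^{\theta^2e_b/2}\int_0^\infty\xi^{\kappa_1}H_b(\xi)\,d\xi.
\]
By Proposition \ref{prop:comp}, the tail of $\Xi_b$ is an admissible datum. So $H_b$ obeys the bounds of Lemma \ref{lem:H} with $s=r$.

For fixed $r$, $\Theta_N$ converges to a limit $\Theta$. If $m=1$, it does not depend on $N$. If $m\ge2$, then
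\[
\psi^B=\psi'^B+(\sigma_--\sigma(\lambda^1+))\,\phi^B(\lambda^1),
\]
where $\psi'$ has profile $\sigma'$. After division by $N'$, the tile becomes a square $D$ of side $e^r$. On the cells, $\phi^B(\lambda^1)$ converges uniformly, jointly with $\phi^B$, to a continuous field that is a function of $h^D$. Here tightness comes from Lemma \ref{lem:reg}(b), and the covariances converge because the Green functions do. By \eqref{eq:joint} and the induction hypothesis, $\hat\Xi_b$ converges in law. Dominated convergence then applies to $\Theta_N$.

Next let $0\le s\le C_\eta$ and $T'=T-r-s$. Let $W_b$ be independent of $\psi^B$, of the form
\begin{equation}\label{eq:W}
W_b=\big(\sigma_-^2s+e_b-C\eta\big)^{1/2}\zeta\pm C\sqrt\eta\,(|\zeta_1|+|\zeta_2|+|\zeta_3|).
\end{equation}
Consider the datum $F^\pm=\min\big(1,\sum_b\PP(\Xi_b+W_b\ge\cdot)\big)$ at time $T'$. It is admissible, by \eqref{eq:amgm}. We claim that
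\begin{equation}\label{eq:norm}
\|F^\pm\|=e^{-2s}(1+O(\sqrt\eta))\Theta_N+o_r(1).
\end{equation}
Put $d_s=2s/\theta+\theta\sigma_-^2s/2$. For $\xi\ge0$ and large $r$,
\[
H^{F^\pm}(T',\xi)=e^{-\theta d_s}\sum_b\E\big[e^{\theta W_b}H_b(\xi+d_s-W_b)\big].
\]
We have $e^{-\theta d_s}\E e^{\theta W_b}=e^{-2s+\theta^2e_b/2}(1+O(\sqrt\eta))$. Also, a shift of the argument by $z$ changes $\int_0^\infty\xi^{\kappa_1}H_b$ by at most $\eta$ times itself, plus $C_\eta(1+z^2)\sup H_b$. Since $\sup H_b\le C_\eta r^{-1/2}$, this proves \eqref{eq:norm}.

\smallskip
\emph{Step 3: upper bound.} Each point of $NA$ lies in a cell for a proportion at least $1-2\eta$ of the translates of the grid. Apply this to the point where the maximum is attained. For a suitable translate, $(1-2\eta)p_N(y)$ is at most the probability that $\psi\ge m_N+y$ somewhere in a cell.

Choose $s\in[C_\eta',C_\eta'+1]$, with $C'_\eta$ large, such that $T'=j\log2$ for an integer $j$. Group the tiles into blocks of $2^j\times2^j$ tiles. At most $(1+\eta)\alpha^2e^{2s}$ blocks meet $NA$. Give each block an independent tree field $(Y_B)$ on $[0,T']$. For $v\in b\subset B$, let
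\[
\Gamma^+_v=Y_B+(\sigma_-^2s+e_b-C\eta)^{1/2}\zeta^b+C_\eta\,\frac{(v-z_b)\cdot(\zeta_1^b,\zeta_2^b)}\ell+\nu_v\zeta^b_3.
\]
Here $z_b$ is the center of $b$, and the Gaussian variables are independent over all cells. If $\varepsilon$ is small, \eqref{eq:G3} lets us choose $\nu_v\in[0,C\sqrt\eta]$ so that $\Var\Gamma^+_v=\Var\Gamma_v$.

Within a cell, $\Gamma^+$ has larger increments than $\Gamma$, by \eqref{eq:G2}. For points in different cells,
\[
\Cov(\Gamma_v^+,\Gamma_w^+)\le J\big(0,(\rho(v,w)\wedge(T-r)-s+2)_+\big).
\]
By \eqref{eq:G1}, this is at most $\Cov(\Gamma_v,\Gamma_w)$, since $s$ is large and $\rho(v,w)\ge\log(1/\alpha)-1$.

Apply Slepian's inequality conditionally on the fields $\psi^B$. The maximum of $\psi^B+\Gamma^+$ over the cells of $B$ is at most $Y_B+\max_b(\Xi_b+W_b)$, with the plus sign in \eqref{eq:W}. By Lemma \ref{lem:marks}(a), each block contributes at most $4u^{F^+/4}(0,m_N+y)$. Proposition \ref{prop:tail} and \eqref{eq:norm} give
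\begin{equation}\label{eq:up}
P^+\le(1+C\sqrt\eta)K_*\alpha^2\Theta+o_r(1).
\end{equation}

\smallskip
\emph{Step 4: lower bound.} Use only the tiles contained in $NA$, and fix $s=C'_\eta$. Take the finite-range field $(X_B)$ on $[0,T']$ with $x_B=z_B/(K_1N)$, where $K_1=K_1(\eta)$ is large. Let $K_2=K_2(\eta)$ be much larger than $K_1e^s$.

Call a cell \emph{marked} if $\hat\Xi_b\ge r^{1/5}$. Call it \emph{isolated} if it is marked and no other cell is marked in the tiles within distance $K_2\ell$, its own tile included. For an isolated cell $b\subset B$, let $v_b$ be the point where $\Xi_b$ is attained, and put
\[
\Gamma^-_b=X_B(T')+(\sigma_-^2s+e_b-C\eta)^{1/2}\zeta^b+\nu_b\zeta^b_3.
\]
Choose $\nu_b\in[0,C\sqrt\eta]$ so that, given the fields $\psi^B$, the variables $\Gamma^-_b$ and $\Gamma_{v_b}$ have the same variance. For two isolated cells, their separation and \eqref{eq:G1} give
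\[
\Cov(\Gamma^-_b,\Gamma^-_{b'})\ge J(0,\rho(v_b,v_{b'})+\log K_1)-C\ge\Cov(\Gamma_{v_b},\Gamma_{v_{b'}}).
\]
By Slepian's inequality, it suffices to bound $\PP(\max_B(X_B(T')+\tilde\Xi_B)\ge m_N+y)$ from below. Here $\tilde\Xi_B=\Xi_b+W_b$, with the minus sign in \eqref{eq:W}, if $B$ contains an isolated cell $b$. Otherwise $\tilde\Xi_B=-\infty$.

Define $\Xi^\circ_B$ in the same way, but require only that $b$ be the unique marked cell of $B$. These variables are independent and dominate the $\tilde\Xi_B$. Let $F^\circ\le F^-$ be their tail function. A cell is marked with probability at most $C_\eta e^{-\theta r^{1/5}}$. Hence $\sup F^\circ=o_r(1)$ and $\PP(\tilde\Xi_B\ge\cdot)\ge(1-o_r(1))F^\circ$.

So Lemma \ref{lem:marks}(b) applies, with $M=M(\eta)$ and $|I|e^{-2T'}\to\alpha^2e^{2s}$. With Proposition \ref{prop:tail}, it gives
\[
P^-\ge(1-C\eta-o_r(1))K_*\alpha^2e^{2s}\liminf_N\|F^\circ\|-o_r(1).
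\]

It remains to compare $F^\circ$ with $F^-$. Let $\Upsilon(z)=(1+z)e^{\theta z}$ for $z\ge0$, and $\Upsilon(z)=e^{2\theta z}$ for $z<0$. Integrating over $W_b$, we get
\[
\|F^-\|-\|F^\circ\|\le C_\eta\sum_b\E[\Upsilon(\hat\Xi_b);\hat\Xi_b<r^{1/5}]+C_\eta\sum_{b\ne b'}\E[\Upsilon(\hat\Xi_b);\hat\Xi_{b'}\ge r^{1/5}].
\]
The first sum is at most $C_\eta r^{2/5}\max_b\sup H_b\le C_\eta r^{-1/10}$.

For the second sum, enlarge the cells of $B$ to disjoint squares $\hat b\subset B$. On $b$ we have $\psi^B=\psi^{\hat b}+\sigma_-(\phi^B-\phi^{\hat b})$. Thus $\hat\Xi_b\le\hat\Xi'_b+\mathcal R$, where $\hat\Xi_b'$ is defined from $\psi^{\hat b}$ and $\mathcal R\ge0$ bounds all the harmonic parts. The variables $\hat\Xi'_b$ and $\mathcal R$ are independent. The $\hat\Xi'_b$ obey the same tail bounds as the $\hat\Xi_b$. By Lemma \ref{lem:reg}(a), $\mathcal R$ has Gaussian tails, uniformly in $r$ and $N$. So the second sum is at most $C_\eta re^{-\theta r^{1/5}}$.

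Therefore $\|F^\circ\|=\|F^-\|+o_r(1)$, and \eqref{eq:norm} gives
\begin{equation}\label{eq:low}
P^-\ge(1-C\sqrt\eta)K_*\alpha^2\Theta-o_r(1).
\end{equation}
The numbers $P^\pm$ do not depend on $r$. Combining \eqref{eq:up} with \eqref{eq:low} and letting $r\to\infty$ proves \eqref{eq:goal}.
\end{proof}

\appendix

\section{Technical lemmas}

We use the standard estimates on the potential kernel and on discrete harmonic functions from \cite{LL}. Let $d_v=d(v,\partial R)$. Comparing $R$ with a half-plane and with the square of radius $d_v$ about $v$ gives
\begin{equation}\label{eq:green}
G_R(v,w)=\log_+\frac{d_v}{\|v-w\|\vee1}+O(1),\qquad v\in R^o,\ w\in\Z^2.
\end{equation}

\begin{lemma}\label{lem:cov}
Estimate \eqref{eq:cov} holds.
\end{lemma}

\begin{proof}
Let $r=N^{1-\lambda}$. By \eqref{eq:green},
\[
\Cov(\phi^R_v(\lambda),\phi^R_w)=G_R(v,w)-G_{R\cap[v]_\lambda}(v,w)=\log_+\frac{d_v}{\|v-w\|\vee r}+O(1).
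\]
If $\lambda'\ge\lambda$, then $\phi^R_w(\lambda')$ is an average of values of $\phi^R$ at points within distance $r$ of $w$. Hence, with $\rho=\rho(v,w)$,
\[
\Cov(\phi^R_v(\lambda),\phi^R_w(\lambda'))=\int_{\tau_v\wedge\rho}^\rho\one\{t<\lambda n\}\one\{t<\lambda'n\}\,dt+O(1).
\]
Replacing $\tau_v$ by $\tau_w$ changes the integral by $O(1)$, because $|d_v-d_w|\le\|v-w\|$. So the formula also holds for $\lambda'<\lambda$. Integrate in $\lambda$ and $\lambda'$ against the finite signed measure $\sigma(1)\delta_1-d\sigma$. This measure integrates $\one\{t<\lambda n\}$ to $\sigma(t/n)$ for a.e.\ $t<n$.
\end{proof}

\begin{lemma}\label{lem:reg}
(a) Let $R\subset R'$, $\Phi=\phi^{R'}-\phi^R$ and $v\in R^o$. For $x,x'$ within distance $d_v/4$ of $v$, we have $\Var(\Phi_x-\Phi_{x'})\le C\|x-x'\|^2/d_v^2$.

(b) Let $r=N^{1-\lambda}$ and $0<\varepsilon\le1/2$. If $d_v\ge\varepsilon r$ and $\|v-w\|\le\varepsilon r/16$, then $\Var(\phi^R_v(\lambda)-\phi^R_w(\lambda))\le C_\varepsilon\|v-w\|/r$.
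\end{lemma}

\begin{proof}
(a) By \eqref{eq:green}, $\Cov(\Phi_x,\Phi_{x'})=\log(d(v,\partial R')/d_v)+O(1)$ for $x,x'$ within distance $d_v/2$ of $v$. So $x\mapsto\Phi_x-\Phi_v$ is a bounded $L^2$-valued harmonic function there. Apply the gradient estimate.

(b) Let $A=R\cap[v]_\lambda\cap[w]_\lambda$ and $\Phi=\phi^R-\phi^A$. By (a), $\Var(\Phi_v-\Phi_w)\le C_\varepsilon\|v-w\|^2/r^2$. Next,
\[
\Var(\Phi_v-\phi^R_v(\lambda))=G_{R\cap[v]_\lambda}(v,v)-G_A(v,v),
\]
which is an average of $G_{R\cap[v]_\lambda}(z,v)$ over $z\in\partial A$. Such a point $z$ is within distance $\|v-w\|$ of the boundary of $R\cap[v]_\lambda$, and at distance at least $c\varepsilon r$ from $v$. Comparison with a half-plane bounds the Green function by $C_\varepsilon\|v-w\|/r$. The same argument applies to $w$.
\end{proof}

\begin{lemma}\label{lem:markov}
Let $R\subset R'$ have sides $O(N)$, let $\Phi=\phi^{R'}-\phi^R$, and let $\varepsilon>0$. Then, as $N\to\infty$,
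\[
\E\max_{v\in R:\,d(v,\partial R)\ge\varepsilon N}\big|\psi^{R'}_v-\psi^R_v-\sigma_0\Phi_v\big|\to0.
\]
\end{lemma}

\begin{proof}
Put $\lambda_N=n^{-1}\log(1/\varepsilon)$. For $\lambda\ge\lambda_N$ we have $[v]_\lambda\subset R$, so $\phi^{R'}_v(\lambda)=\phi^R_v(\lambda)+\Phi_v$. Therefore
\[
\psi^{R'}_v-\psi^R_v-\sigma_0\Phi_v=-\int_{(0,\lambda_N)}\big(\phi^{R'}_v(\lambda)-\phi^R_v(\lambda)-\Phi_v\big)\,d\sigma(\lambda).
\]
For $\lambda<\lambda_N$, the three fields in the integrand have variance at most $C_\varepsilon$. By Lemma \ref{lem:reg} and Dudley's entropy bound, their maxima in absolute value have expectation at most $C_\varepsilon$. Finally, $|d\sigma|((0,\lambda_N))\to0$.
\end{proof}

\end{document}
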